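# The $N$-channel white-noise Schrödinger operator and random band matrices in the unitary class: exact level statistics from Wigner–Dyson to Poisson

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain the distribution of the number of levels in an energy interval for quasi-one-dimensional systems of the unitary class whose length is comparable to the localization length. Its generating function is a Fredholm determinant with a translation-invariant kernel, built from Brownian motions on the sphere and on the hyperbolic plane. This determines the level-spacing distribution throughout the crossover from Wigner–Dyson to Poisson statistics. We prove the formula for a unitary and a Hermitian ensemble of band matrices of critical width. We also prove it for the $N$-channel white-noise Schrödinger operator with random boundary conditions, at fixed disorder and any energy inside the band.

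## 1 Introduction and summary

The levels of a short disordered wire repel like those of a large random matrix, while those of a long wire are independent. For $M\times M$ band matrices the change occurs at bandwidth of order $\sqrt M$ [FM]. In between, the spacing distribution has traditionally been described by fitted interpolation formulas [CIM]. The supersymmetric $\sigma$-model [EL] gives access to the pair correlation function [AF, KM], but the probability of a gap involves correlations of all orders.

On the rigorous side, Yau and Yin [YY] proved Wigner–Dyson statistics for wide bands, and Fan and Zou [FZ] studied the Poisson side. Ghosal and Remy [GR] constructed the limiting point process of Gaussian block band matrices at the critical width and identified its two extreme limits. To our knowledge, no analogue of Gaudin's determinant formula was known in the crossover.

Our starting point is the white-noise operator studied by Fyodorov [F], who lists finite-length counting statistics among the problems beyond his stationary method. In the unitary class, Fyodorov and Le Doussal [FLD] counted the levels below one energy as windings of free fermions. Level statistics in the bulk involve two energies. We show that this problem also has a free-fermion form.

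### 1A Outline of the main results

**1. Three models.** Split $\mathbb C^M$, $M=NL$, into $L$ slices $\mathbb C^N$. Let $S_0,\dots,S_L$ be independent Haar unitaries. For $0<j<L$ the matrix $S_j\in U(2N)$ acts on slices $j$ and $j+1$, while $S_0,S_L\in U(N)$ act on the first and last slice. The *unitary band matrix*, a scattering zipper in the sense of [MSB], is
$$\mathcal U=\mathcal E\mathcal O,\qquad \mathcal E=\bigoplus_{j\text{ even}}S_j,\qquad \mathcal O=\bigoplus_{j\text{ odd}}S_j .$$
We write its eigenvalues as $e^{-iE_\alpha}$, with $-\pi<E_\alpha\le\pi$.

Put $X(S)=i(S+1)(S-1)^{-1}$. For Haar $S\in U(d)$ this is a *Cauchy matrix*, with density proportional to $\det(1+X^2)^{-d}$. The *Hermitian band matrix* is the block tridiagonal matrix $H=\sum_jX(S_j)$.

The *white-noise operator* is $\mathcal H_L=-\partial_x^2+W(x)$ on $[0,L]$, where $W$ is Hermitian Gaussian and
$$\mathbb E\,W_{ab}(x)W_{cd}(x')=N^{-1}\delta_{ad}\delta_{bc}\,\delta(x-x').$$
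This is the model of [F] with $\beta=2$ and $J=1$; other $J$ follow by scaling. We impose $\psi'=X\psi$ at each end, with two independent Cauchy matrices $X$. Fix an energy $E$ above the band edge $E^*=-\frac34 2^{2/3}$. Then $2z^3+2Ez=1$ has one root $z_*$ in the upper half-plane. Put $g_*=-1/(2z_*)$.

| model | energy | level density $\varrho$ | reduced length $\ell_N$ |
|---|---|---|---|
| $\mathcal U$, $H$ | $E=0$ | $M/2\pi$ | $L/N=M/N^2$ |
| $\mathcal H_L$ | $E>E^*$ | $NL\operatorname{Im}g_*/\pi$ | $L/\big(4N(\operatorname{Im}z_*)^2\big)$ |

The *unfolded levels* are $\varrho(E_\alpha-E)$. Let $\mathcal N(s)$ be their number in $(0,s]$.

**2. The kernel.** Let $p_t$ be the stationary diffusion on $[-1,1]$ with generator $\partial_p(1-p^2)\partial_p$, that is, the height of a Brownian motion on the sphere. With $b$ a standard real Brownian motion, let
$$du=-2i\kappa V\,dt,\qquad dV=(u+2V)\,dt+\sqrt2\,V\,db,\qquad u_0=1,\quad V_0=0 .$$
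Set $\mathsf K(0)=\kappa/\pi$ and, for $t>0$,
$$\mathsf K(-t)=\frac\kappa\pi\,\mathbb E\cos\Big(\kappa\int_0^tp_\tau\,d\tau\Big),\qquad 
\mathsf K(t)=\frac1\pi\operatorname{Im}\mathbb E\,\frac{e^{i\kappa t}}{V_t}. \tag{1}$$
The second expression is the hyperbolic counterpart of the first; see (10).

**3. Counting statistics (Secs. 2–4 and 6).**

**Theorem 1.** *Let $N\to\infty$ with $\ell_N\to\ell\in(0,\infty)$. In all three models the unfolded levels converge in law to the same translation-invariant point process. For $s>0$ and $|1-\gamma|\le1$, with $\kappa=\pi s/\ell$,*
$$\lim\mathbb E(1-\gamma)^{\mathcal N(s)}=\det(1-\gamma\mathsf K)_{L^2(0,\ell)}:=\sum_{n\ge0}\frac{(-\gamma)^n}{n!}\int_{[0,\ell]^n}\det\big[\mathsf K(t_b-t_a)\big]\,d^nt. \tag{2}$$

For $\mathcal U$ there is also an exact formula at every $N$ and $L$ (Proposition 2).

**4. Level spacings (Sec. 5).** Let $D_\ell(s)$ be the determinant (2) at $\gamma=1$.

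**Theorem 2.** *The function $D_\ell$ is smooth on $[0,\infty)$. The mean empirical distribution of unfolded nearest-neighbour spacings of $\mathcal U$ converges weakly to the law with density $D_\ell''$, and*
$$D_\ell''(s)=\pi^2\,\frac{\sinh^2\ell-\ell^2}{\ell^4}\,s^2+O(s^4),\qquad s\to0. \tag{3}$$
*At fixed $s$, the law (2) tends to that of the sine process as $\ell\to0$, and to the Poisson law of mean $s$ as $\ell\to\infty$.*

### 1B The mechanisms behind the approach

The variable of the determinant (2) is the *position along the wire*. We raise the energy across the chosen interval one slice at a time and record in which slice each level is crossed. These positions form a stationary determinantal process.

Counting by relative Prüfer phases goes back, for one channel, to [KS, VV], and free fermions appear in the unitary class in [BRe, FLD]. Here we compare the solution coming from the left at one energy with the solution coming from the right at the other. This makes the relative phase stationary.

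To reach the white-noise operator we follow a few entries of the resolvent as the sample grows. They converge to the same diffusion in the Siegel half-space as for $H$.

## 2 Levels as windings of a stationary gas

For a unitary $S=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ put
$$\pi_1S=a+b(1-d)^{-1}c,\qquad \pi_2S=d+c(1-a)^{-1}b .$$
By Schur's formula, $X(\pi_1S)$ and $X(\pi_2S)$ are the diagonal blocks of $X(S)$. For blocks of any sizes, $\pi_1$ and $\pi_2$ send Haar measure to Haar measure [N]. Fix $\omega=2\pi s/M<2\pi$.

**Proposition 1.** *There are $R_1,\dots,R_L\in U(N)$ such that, for $\mathcal U$, the number $\mathcal N(s)$ is almost surely the total number of their eigenvalues on the arc $\{e^{-i\alpha}:0<\alpha<\omega\}$. The matrix $R_1$ is Haar, and the spectra form a Markov chain. Its transition law is that of $\operatorname{spec}\pi_2S$ given $\pi_1S=e^{i\omega}R_j$, for Haar $S\in U(2N)$.*

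*Proof.* Consider $\mathcal E\,\mathrm{diag}(e^{i\omega_j})\,\mathcal O$, with one phase per slice. When the $\omega_j$ increase, its eigenvalues move counterclockwise. The number of passages through $1$ depends only on the endpoints of the path, because the argument of the determinant changes by $N\sum_j\Delta\omega_j$.

Raising all $\omega_j$ together from $0$ to $\omega$ gives $\mathcal N(s)$ passages. Now raise them one after another, from left to right.

A fixed vector and its image under $\mathcal O$ give a right-moving amplitude $f_j$ and a left-moving amplitude $h_j$ on each slice. After multiplication by scalar phases they satisfy
$$(h_j,f_{j+1})=S_j(e^{i\omega_j}f_j,h_{j+1}),\qquad f_1=S_0h_1,\qquad h_L=S_Le^{i\omega_L}f_L .$$
While $\omega_j$ is being raised, the equations on the left reduce to $f_j=A_jh_j$, and those on the right to $h_j=e^{i\omega_j}B_jf_j$. The elimination is possible because the diagonal blocks of the interior matrices almost surely have norm less than one. The unitary $A_j$ depends on $S_0,\dots,S_{j-1}$, and $B_j$ on $S_j,\dots,S_L$.

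The passages therefore occur when $e^{i\omega_j}B_jA_j$ has eigenvalue $1$. Take $R_j=B_jA_j$. Since $A_1=S_0$, the matrix $R_1$ is Haar.

The elimination of one block reads
$$\pi_1\tilde S=e^{i\omega}B_jA_j,\qquad \pi_2\tilde S=A_{j+1}B_{j+1},\qquad \tilde S=S_j\,\mathrm{diag}(e^{i\omega}A_j,B_{j+1}).$$
Given $S_0,\dots,S_{j-1}$, the matrix $\tilde S$ is Haar. Conditioning further on $\pi_1\tilde S$ fixes $B_j$, and hence $R_1,\dots,R_j$. The conditional law of $\operatorname{spec}\pi_2\tilde S$ depends only on $\operatorname{spec}\pi_1\tilde S$, by conjugation invariance. ∎

## 3 Fermionization

### 3A The two diagonal blocks of a Cauchy matrix

Write $\Delta$ for the Vandermonde determinant, and put
$$F(x,x')=\int_0^\infty\big|(x+i)(x'+i)-\rho\big|^{-2N-2}d\rho .$$
The substitutions $\rho=Y(1+x^2)$ and $x'=Yx+(1+Y)\tau$ give
$$(\mathsf P\phi)(x):=c_N(1+x^2)^N\!\int F(x,x')\phi(x')\,dx'=c_N\int_0^\infty\!\!\int_{\mathbb R}\frac{\phi(Yx+(1+Y)\tau)\,d\tau\,dY}{(1+Y)^{2N+1}(1+\tau^2)^{N+1}} . \tag{4}$$
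We choose $c_N^{-1}=\pi4^{-N}\binom{2N}N\mathrm B(N,N+1)$. By (4), $\mathsf P$ maps $(1+|x|)^{N-1}$ to a function bounded by a multiple of it. By Schur's test, $\mathsf P$ is bounded and self-adjoint on $L^2((1+x^2)^{-N}dx)$.

**Lemma 1.** *The spectra of the two $N\times N$ diagonal blocks of a $2N\times2N$ Cauchy matrix have joint density proportional to $\Delta(x)\Delta(x')\det[F(x_a,x'_b)]$.*

*Proof.* By the Harish-Chandra–Itzykson–Zuber and Andréief formulas, a unitarily invariant matrix with eigenvalue density proportional to $\Delta(x)\det[w_b(x_a)]$ has Fourier transform proportional to $\det[\hat w_b(k_a)]/\Delta(k)$.

For the Cauchy matrix the $w_b$ span the functions $P(x)(1+x^2)^{-2N}$ with $\deg P<2N$. Put $h_\nu=x^\nu(1+x^2)^{-N-1}$ for $\nu=0,1$. The $2N$ derivatives $\partial^jh_\nu$, $j<N$, lie in this space. They are independent, as their poles at $\pm i$ show. So the Fourier transform is proportional to $\det[k_a^j\hat h_\nu(k_a)]/\Delta(k)$.

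Divide the $2N$ variables into two groups $k,k'$ of size $N$. This ratio equals
$$\pm\frac{\det[\Phi(k_a,k'_b)]}{\Delta(k)\Delta(k')},\qquad \Phi(k,k')=\frac{\hat h_0(k)\hat h_1(k')-\hat h_1(k)\hat h_0(k')}{k-k'} . \tag{5}$$
To verify this classical identity, divide each row by $\hat h_0$ and put $f=\hat h_1/\hat h_0$. From the row of $k_a$ subtract the rows of the $k'_b$, with the Lagrange interpolation weights $l_b(k_a)$. The first $N$ entries vanish, and the others become $\sum_bl_b(k_a)(f(k_a)-f(k'_b))k_b'^{\,j}$. Factoring this matrix product gives (5).

In dimension two, the first formula of the proof shows that $\Phi$ is proportional to the Fourier transform of the diagonal of a matrix with density $\det(1+X^2)^{-N-1}$. Thus $\Phi\propto\hat F$. The claimed density is integrable by (4), and the same two formulas show that its Fourier transform is proportional to (5). ∎

### 3B The one-particle operator

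Pass to the unit circle by $\zeta=(x+i)/(x-i)$ and $\phi(x)=(x-i)^{N-1}f(\zeta)$. Let $\Pi$ project onto the span of $1,\zeta,\dots,\zeta^{N-1}$.

**Lemma 2.** *In the basis $\zeta^m$, the operator $\mathsf P$ has three diagonal blocks.*

*(a) For $0\le m<N$ it is the inverse of the symmetric stochastic matrix*
$$\mathsf Q_{mm'}=N\int_0^1\mathsf b_m(\theta)\mathsf b_{m'}(\theta)\,d\theta,\qquad \mathsf b_m(\theta)=\tbinom{N-1}m\theta^m(1-\theta)^{N-1-m}.$$

*(b) Let $\xi>0$ have density proportional to $\xi^N(1+\xi)^{-2N-1}$. For $h$ rational without poles in the closed disc,*
$$\mathsf P[\zeta^Nh]=\zeta^N\,\mathbb E\Big[\frac1{\xi+1-\zeta}\,h\Big(\frac\xi{\xi+1-\zeta}\Big)\Big].$$

*(c) The block $m<0$ is obtained from the block $m\ge N$ by $m\mapsto N-1-m$.*

*Proof.* (a) By (4), $\mathsf P$ preserves the polynomials $\phi$ of degree at most $N-1-j$, and multiplies the leading coefficient by
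$$\mu_j=\frac{(N-1-j)!\,(N+j)!}{(N-1)!\,N!}.$$
These $\phi$ correspond to the $f$ vanishing to order $j$ at $\zeta=1$. Equivalently, the coefficients of $f$ are orthogonal to all polynomials in $m$ of degree less than $j$. By self-adjointness, the eigenvectors are the orthogonal polynomials of the uniform measure on $\{0,\dots,N-1\}$, with eigenvalues $\mu_j$.

The matrix $\mathsf Q$ is the beta-binomial chain of [DKS]. It maps $m(m-1)\cdots(m-j+1)$ to $\mu_j^{-1}(m+1)\cdots(m+j)$. It therefore has the same eigenvectors and the inverse eigenvalues.

(b) Put $q_\pm=(x\pm i)(x'\pm i)$, so that the integrand of $F$ is $[(\rho-q_+)(\rho-q_-)]^{-N-1}$. Close the $x'$-integral in the lower half-plane, where the only pole is $q_+=\rho$. With $q_+$ as variable,
$$\int F\phi\,dx'=\frac{2\pi i(-1)^N}{(x+i)N!}\int_0^\infty\partial_{q_+}^N\Big[\frac{\phi}{(\rho-q_-)^{N+1}}\Big]_{q_+=\rho}d\rho .$$
The function $\phi$ vanishes to order $N$ at $q_+=0$ and is $O(|q_+|^{N-1})$ at infinity. Integration by parts along the line $q_+=\rho$ therefore replaces $\partial_{q_+}^N$ by $(-\partial_\rho)^N$, without boundary terms. Since $q_+-q_-=2i(x+x')$,
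$$\mathsf P\phi(x)=\frac{(1+x^2)^N}{\mathrm B(N,N+1)}\int\frac{\phi(x')\,dx'}{(x+x')^{2N+1}}$$
along the ray $x'=-i+\xi(x-i)$, $\xi>0$. On this ray $x+x'=(1+\xi)(x-i)$ and $x'-i=(\xi+1-\zeta)(x-i)$, which gives (b).

(c) The kernel in (4) is real, and complex conjugation of $\phi$ sends $m$ to $N-1-m$. ∎

### 3C The exact kernel

Put $\bar m=m-\frac{N-1}2$ and $\mathsf T=\mathrm{diag}(e^{i\omega\bar m})\,\mathsf P$.

**Proposition 2.** *The pairs $(j,\zeta)$ with $\zeta\in\operatorname{spec}R_j$ form a determinantal process. Its kernel with respect to normalized arc length is*
$$K(j,\zeta;j',\zeta')=\begin{cases}(\mathsf T^{j'-j}\Pi)(\zeta,\zeta'),&j'\le j,\\[2pt] -\big(\mathsf T^{j'-j}(1-\Pi)\big)(\zeta,\zeta'),&j'>j.\end{cases}$$

*Proof.* By Proposition 1 and Lemma 1, the joint density is proportional to
$$\overline{\Delta(\zeta^{(1)})}\ \prod_{j<L}\det\big[\mathsf T(\zeta^{(j)}_a,\zeta^{(j+1)}_b)\big]\ \Delta(\zeta^{(L)}).$$
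The Eynard–Mehta theorem [EM, BRa] states that such a process is determinantal, with kernel
$$\mathsf T^{L-j}\Pi(\Pi\mathsf T^{L-1}\Pi)^{-1}\Pi\mathsf T^{j'-1}-1_{j<j'}\mathsf T^{j'-j}.$$
By Lemma 2, $\mathsf T$ commutes with $\Pi$ and is invertible on its range. ∎

## 4 Large $N$: the crossover kernel

We prove (2) for $\mathcal U$. Here $\omega\sim2\kappa/N^2$. Write $\zeta=e^{-i\alpha}$ and $\zeta'=e^{-i\alpha'}$, and multiply $K$ by $e^{i(\alpha-\alpha')(N-1)/2}$, which changes no determinant. For the moment keep only the points with $\delta\omega\le\alpha\le(1-\delta)\omega$, where $\delta>0$ is fixed.

**The case $n=j-j'\ge0$.** Let $m_l$ be the stationary chain with transition matrix $\mathsf Q$. By Lemma 2(a),
$$K=N\,\mathbb E\exp\Big(-i\omega\sum_{l=1}^n\bar m_l\Big)+O(1).$$
The variable $p=2\bar m/N$ has conditional mean increment $-2p/(N+1)$, variance $2(1-p^2)/N+O(N^{-2})$, and fourth moment $O(N^{-2})$. It converges to $p_t$ in the time $t=l/N$. Hence $N\omega K/2\pi$ is bounded, and tends to $\mathsf K(-t)$ when $n/N\to t$.

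**The case $n=j'-j\ge1$.** Put $\omega_0=\alpha'$, $\omega_n=\omega-\alpha$, and $\omega_l=\omega$ in between. Let $\zeta_l=e^{i\omega_l}$ and $\Omega=\sum_l\omega_l$.

By Lemma 2(b), $\mathsf P$ sends $h=1/(u-u'\zeta)$ to the mean of $1/(u+\xi(u-u')-u\zeta)$. Start from the Szegő kernel and alternate this map with the rotations. Writing $v=u-u'$ and adding the block (c), we find
$$K=-2\operatorname{Re}\Big[e^{i(N+1)\Omega/2}\,\mathbb E\,v_n^{-1}\Big], \tag{6}$$
$$u_l=u_{l-1}+\xi_lv_{l-1},\qquad v_l=\xi_lv_{l-1}+(1-\zeta_l)u_{l-1},\qquad u_0=1,\quad v_0=1-\zeta_0,$$
where the $\xi_l$ are independent copies of $\xi$.

To justify (6) on the circle, put $g_l=u_{l-1}/u_l$ and $g_0=1$. Then $v_l=u_l(1-\zeta_lg_l)$ and $g_l^{-1}=1+\xi_l(1-\zeta_{l-1}g_{l-1})$. For $\omega\le\pi/2$, induction gives $|g_l|\le1$ and $0\le\arg g_l\le\pi/2$. Consequently
$$|v_l|\ge\sin\omega_l,\qquad |v_l|\ge|u_l(1-g_l)|=\xi_l|v_{l-1}|. \tag{7}$$
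The first bound persists when $\zeta_0$ and $\zeta_n$ are moved radially inwards. So the Abel means of the integrable kernel $K$ converge to (6).

Let $e_l=\xi_1\cdots\xi_l$ and $\Xi=\max_{l\le L}e_l^{\pm1}$. Since $\mathbb E\xi^r=1+O(1/N)$ for each fixed real $r$, Doob's inequality bounds each moment of $\Xi$ uniformly for large $N$. With $\tilde v_l=v_l/e_l$ the recursion becomes
$$u_l-u_{l-1}=e_l\tilde v_{l-1},\qquad \tilde v_l-\tilde v_{l-1}=(1-\zeta_l)u_{l-1}/e_l. \tag{8}$$

Put $\theta_l=\Xi^2(l+1)^2\omega$. As long as $\theta_l\le\frac14$, induction gives $|u_l-1|\le\theta_l$. Then $|\arg(i\tilde v_l)|\le2\theta_l$ and $|\tilde v_l|\ge c_\delta(l+1)\omega/\Xi$. By (7), $|\tilde v_l|$ never decreases. Hence, for all $n\le L$,
$$|v_n|\ge c_\delta(n+1)\omega\,\Xi^{-3},\qquad |\arg(iv_n)|\le C\theta_n .$$
Since $\Omega\le(n+1)\omega$, formula (6) now gives $|K|\le C_\delta N$.

The variable $\xi$ is a ratio of independent Gamma variables with parameters $N+1$ and $N$. So $\log\xi$ has mean $1/N$, variance $2/N+O(N^{-2})$ and fourth moment $O(N^{-2})$. Thus $e_{\lfloor Nt\rfloor}$ converges in law to
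$$\mathsf e_t=\exp(\sqrt2\,b_t+t).$$
Along any uniformly convergent realization, (8) shows that $i\tilde v_{\lfloor Nt\rfloor}/(N\omega)$ tends to the solution of
$$(\mathsf e\varphi')'=-2i\kappa\,\mathsf e\varphi,\qquad \varphi(0)=0,\quad \varphi'(0)=1 .$$
By Itô's formula, $u_t=\mathsf e_t\varphi'(t)$ and $V_t=\mathsf e_t\varphi(t)$. The lower bound on $|v_n|$ gives uniform integrability. Therefore $N\omega K/2\pi\to\mathsf K(t)$ when $n/N\to t>0$.

**Conclusion.** The rescaled kernel is bounded and converges off the diagonal. By Hadamard's inequality and dominated convergence, the generating function of the retained points tends to (2) with $\gamma$ replaced by $(1-2\delta)\gamma$. The discarded points have mean number $2\delta s$. Letting $\delta\to0$ proves (2) for $\mathcal U$. ∎

## 5 The spacing distribution

We prove Theorem 2.

**Smoothness.** Let $\lambda_n>0$ be the Dirichlet eigenvalues of $-\mathsf e^{-1}\partial\,\mathsf e\,\partial$ on $[0,t]$, and now let $\Xi=\max_{[0,t]}\mathsf e^{\pm1}$. Hadamard factorization and the min–max principle give
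$$V_t=V_t^0\prod_n\Big(1-\frac{2i\kappa}{\lambda_n}\Big),\qquad V^0_t=\int_0^t\frac{\mathsf e_t}{\mathsf e_\tau}\,d\tau\ge\frac t{\Xi^2},\qquad \sum_n\frac1{\lambda_n}\le\Xi^2t^2. \tag{9}$$
For $\operatorname{Im}\kappa\ge0$ every factor has modulus at least one, so
$$|\partial_\kappa^j(e^{i\kappa t}/V_t)|\le C_j(t+\Xi^2t^2)^j/V_t^0 .$$
Thus each $\kappa$-derivative of $\mathsf K$ is bounded for bounded $t$, and $|\mathsf K|\le C\kappa$ there. The series (2) may be differentiated termwise, and $D_\ell'(0)=-1$.

**Spacings.** The spectrum of $\mathcal U$ is rotation invariant. Its mean empirical spacing distribution $\nu_N$ therefore has mean one and satisfies
$$\int\min(\sigma,s)\,d\nu_N(\sigma)=1-\mathbb P(\mathcal N(s)=0).$$
The $\nu_N$ are tight, and every limit has density $D_\ell''$.

**The two limits.** Let $\ell\to0$, so that $\kappa t\le\pi s$ and $\kappa t^2\to0$. Then $p_\tau$ is asymptotically constant on $[0,t]$, and $V_t/t\to1$ by (9). In the variable $x=\kappa t/\pi$, both halves of $\pi\mathsf K/\kappa$ converge boundedly to $\sin(\pi x)/\pi x$.

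Let $\ell\to\infty$, so that $\kappa\to0$. For $t>0$, Jensen's inequality gives $\pi|\mathsf K(t)|\le\mathbb E(1/V_t^0)\le t^{-1}e^{-t/6}$. Hence $\int_0^\infty|\mathsf K|\to0$. Also $|\mathsf K(-t)|\le s/\ell$.

A factorial cumulant of order $n\ge2$ is a multiple of $\int\mathsf K(t_2-t_1)\cdots\mathsf K(t_1-t_n)\,d^nt$. Every cycle contains a step of each sign. Bound one negative step by $s/\ell$ and integrate the others: the cumulant tends to zero. This is the Poisson limit.

**Level repulsion.** Let $\hat p$ be the diffusion on $[1,\infty)$ with generator $\partial_p(p^2-1)\partial_p$, the height of Brownian motion on the hyperboloid. For $\kappa=i\epsilon$, $\epsilon>0$,
$$\mathbb E_p\,e^{-\epsilon\int_0^t(\hat p-1)}=\mathbb E\big[u_t^{-1}e^{-\epsilon(p-1)V_t/u_t}\big].$$
Indeed, put $y=p-1$ and $\lambda=\epsilon V/u$. The killed generator of $\hat p$ and the generator of $(u,V)$ both multiply $u^{-1}e^{-\lambda y}$ by $\lambda^2y^2+(2\lambda^2-2\lambda-\epsilon)y-2\lambda$. Integrating over $p$ gives
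$$\mathbb E\,\frac{e^{-\epsilon t}}{V_t}=\epsilon\int_1^\infty\mathbb E_p\,e^{-\epsilon\int_0^t\hat p}\,dp=\int_\epsilon^\infty f(t,q)\,dq, \tag{10}$$
where $q=\epsilon p$, $f(0,q)=1$ and $\partial_tf=(\partial_qq^2\partial_q-q)f-\epsilon^2\partial_q^2f$.

The first two terms of the expansion of $f$ in $\epsilon^2$ are
$$f_0=\mathbb E\,e^{-q\int_0^t\mathsf e},\qquad f_1=-\int_0^t\mathbb E\Big[\Big(\mathsf e_\tau^{-1}\!\int_\tau^t\mathsf e\Big)^2e^{-q\int_0^t\mathsf e}\Big]d\tau .$$
The remainder $f-f_0-\epsilon^2f_1$ solves the equation with source $-\epsilon^4\partial_q^2f_1$. It is $O(\epsilon^4)$ in $L^1(dq)$, because the semigroup is an $L^1$ contraction.

Let $m(t)=\mathbb E(\int_0^t\mathsf e)^2=\frac1{12}(e^{6t}-1)-\frac14(e^{2t}-1)$. The coefficients of $\epsilon$ and $\epsilon^3$ in (10) are then $-1$ and
$$\int_0^tm(\tau)\,d\tau-\frac{m(t)}6=-\frac{e^{2t}-1-2t}{12}.$$
The left side of (10) is smooth up to real $\kappa$, and only its odd coefficients contribute to (1). For the other half of the kernel use $\mathbb E\,p_0p_\tau=\frac13e^{-2\tau}$. For both signs of $t$ we obtain
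$$\mathsf K(t)=\frac\kappa\pi\Big[1-\frac{\kappa^2}{12}(e^{2t}-1-2t)+O(\kappa^4)\Big].$$
The $2\times2$ determinant in (2) is therefore $\kappa^4\sinh^2(t_2-t_1)/3\pi^2+O(\kappa^6)$, and the higher terms sum to $O(\kappa^7)$. Integrating,
$$D_\ell(s)=1-s+\frac{\pi^2}{12}\,\frac{\sinh^2\ell-\ell^2}{\ell^4}\,s^4+O(s^6).$$
Since $D_\ell$ is smooth, (3) follows. ∎

## 6 The Hermitian band matrix and the white-noise operator

### 6A From $\mathcal U$ to $H$

Since $H=X(\mathcal E)+X(\mathcal O)$, we have $2i(\mathcal U-1)=(\mathcal E-1)H(\mathcal O-1)$. Substituting $\mathcal E=\mathcal U\mathcal O^*$ gives, in operator norm,
$$H^{-1}=-\tfrac14(\mathcal O-1)X(\mathcal U)(\mathcal O-1)^*+O(1).$$
Let $\Pi_r$ be the spectral projection of $\mathcal U$ onto $|E_\alpha|\le r/M$. Its mean rank is $r/\pi$. Replacing $X(\mathcal U)$ by $X(\mathcal U)\Pi_r$ changes $H^{-1}/M$ by at most $2/r$.

Let $\Gamma$ be a direct sum of independent Haar matrices on the slices. The map $(\mathcal E,\mathcal O)\mapsto(\mathcal E\Gamma^{-1},\Gamma\mathcal O)$ preserves the law and fixes $\mathcal U$. For unit vectors, $\mathbb E|\psi^*\Gamma\psi'|^2\le1/N$. Hence $\Pi_r\mathcal O\Pi_r\to0$ in probability, and $(\mathcal O-1)/\sqrt2$ is asymptotically isometric on the range of $\Pi_r$.

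The nonzero eigenvalues of the truncated matrix are thus $(1+o(1))\frac12\cot(E_\alpha/2)$. Apply Weyl's inequality, let $N\to\infty$, and then $r\to\infty$. The unfolded levels of $H$ and $\mathcal U$ in any bounded window differ by $o(1)$ in probability. Those of $\mathcal U$ have intensity one, so (2) holds for $H$.

### 6B Probing the resolvent

Let $G$ be the resolvent of $H$ or $\mathcal H_L$ at $E$. Let $\chi$ have $k$ columns of independent complex Gaussian white noise, discrete or continuous, of intensity $\epsilon=1/(\pi\varrho)$. Then
$$\mathsf G:=\chi^*G\chi=\sum_\alpha x_\alpha\mathsf g_\alpha\mathsf g_\alpha^*,\qquad x_\alpha=\frac{\epsilon}{E_\alpha-E},$$
where the $\mathsf g_\alpha$ are standard Gaussian vectors in $\mathbb C^k$, independent of each other and of the levels. The next lemma follows an idea of [OV].

**Lemma 3.** *If the off-diagonal entries of $\mathsf G$ converge jointly in law for every $k$, then the unfolded levels converge to a point process determined by these limits.*

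*Proof.* Given the levels, $\mathbb E|\mathsf G_{12}|^2=\sigma:=\sum x_\alpha^2$ and $\mathbb E|\mathsf G_{12}|^{2n}\le C_n\sigma^n$. By the Paley–Zygmund inequality, $\sigma$ is tight.

For $n\ge2$, the product $\mathsf G_{12}\mathsf G_{23}\cdots\mathsf G_{n1}$ has conditional mean $\sum x_\alpha^n$. Its average over $m$ disjoint index sets has conditional variance at most $C_n\sigma^n/m$. So the power sums converge jointly in law, with limits determined by those of $\mathsf G$. They are the moments of $\sum x_\alpha^2\delta_{x_\alpha}$, a measure supported in $[-\sqrt\sigma,\sqrt\sigma]$, which determines the levels. ∎

We show that in both models $\mathsf G$ converges, up to a real multiple of the identity, to
$$\operatorname{Re}\mathsf G_\ell+Y_\ell^{1/2}\mathsf C\,Y_\ell^{1/2},\qquad d\mathsf G_t=\frac i\ell\,dt+2Y_t^{1/2}d\mathsf B_t\,Y_t^{1/2},\quad \mathsf G_0=0. \tag{11}$$
Here $Y=\operatorname{Im}\mathsf G$, the entries of $\mathsf B$ are independent standard complex Brownian motions, and $\mathsf C$ is an independent Cauchy matrix.

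This equation has at most one solution. The martingale part of any solution has second moment $O(t^3)$, so $Y_t/t\to1/\ell$ almost surely as $t\to0$. Afterwards $\log\det Y$ has drift bounded below and constant quadratic variation, so $Y$ remains positive definite. Finally, the coefficient is homogeneous of degree one, hence Lipschitz on each cone of matrices with bounded condition number, apex included.

By the diffusion approximation theorem [EK, Ch. 7, Thm. 4.1], it now suffices to check that the stopped drifts and covariances converge and that the jumps vanish.

We will use one identity twice. Let $\Sigma$ be Hermitian of size $N$, let $y$ be $N\times k$, and let
$$\mathsf G(\mathsf Z)=\mathsf G^D+y^*(\Sigma-\mathsf Z)^{-1}y$$
with $\mathsf G^D$ Hermitian. Put $\mathcal R=(\Sigma-i)^{-1}$ and $A=1+2i\mathcal R$, a unitary matrix. Then $Y=\operatorname{Im}\mathsf G(i)=(\mathcal Ry)^*\mathcal Ry$, and the resolvent identity gives
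$$\mathsf G\Big(i\frac{1+r}{1-r}\Big)-\mathsf G(i)=2i(\mathcal Ry)^*\big[(1-Ar)^{-1}-1\big]\mathcal Ry .$$
Let $r$ be the $N\times N$ corner of an independent Haar matrix in $U(N+d)$. Then $Ar$ has the law of $r$. Applying the map $\pi_1$ that removes $N-k$ of the first $N$ indices, we see that the increment has the law of
$$2iY^{1/2}\big[(1-r_k)^{-1}-1\big]Y^{1/2}, \tag{12}$$
where $r_k$ is the $k\times k$ corner of a Haar matrix in $U(k+d)$. For $d=0$ this produces the Cauchy matrix in (11).

### 6C The band matrix

Keep $X(S_0),\dots,X(S_{j-1})$ and the probes on slices $1,\dots,j$, and subtract $\mathsf Z$ on slice $j$. Eliminating the earlier slices puts the probe matrix in the form $\mathsf G(\mathsf Z)$. Here $A$ is the matrix $A_j$ of Sec. 2 at $\omega=0$, which is Haar. We follow $\mathsf G(i)$ as $j$ increases, in two half-steps.

Adding $X(S_j)$ and slice $j+1$ replaces $i$ by $i(1+r)(1-r)^{-1}$, where $r$ is the upper left block of $S_j$. So the increment is (12) with $d=N$, and $r_k$ has density proportional to $\det(1-r_kr_k^*)^{N-k}$. The mean and the holomorphic second moments vanish by rotation invariance. The covariance is $(4+o(1))Y_{ac}Y_{db}/N$, and the fourth moments are $O(N^{-2}\|Y\|^4)$.

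Adding the probes on the new slice adds a Gaussian matrix to $y$. The conditional mean increment is $\epsilon\operatorname{Tr}\mathcal R=i/L+\operatorname{Tr}A/(iM)$. Its variance is $O(\epsilon\|Y\|+\epsilon^2N)$, which is negligible over $L$ steps.

Hence $\mathsf G(i)$ converges to $\mathsf G_t$ in the time $t=j/N$. The last block $X(S_L)$ is the case $d=0$. This proves (11) for $H$.

### 6D The white-noise operator

Solutions of $(\mathcal H_L-E)\psi=\chi$ obeying the left boundary condition satisfy $\psi'=Z\psi-y$, where
$$Z'=-E-Z^2+W,\qquad y'=-Zy+\chi,\qquad y(0)=0,$$
and $Z(0)$ is Cauchy. Cut the sample at $x$ and impose $\psi'=z\psi$ there, with $\operatorname{Im}z>0$. Since $(y^*\psi)'=\chi^*\psi-y^*y$, the probe matrix is
$$\mathsf G_x(z)=\mathsf G^D_x+y^*\mathcal Ry,\qquad \mathcal R=(Z-z)^{-1},\qquad (\mathsf G^D)'=y^*y .$$
With $g=N^{-1}\operatorname{Tr}\mathcal R$, Itô's formula gives
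$$\begin{aligned}\partial_xg&=(E+z^2+g)\partial_zg+1+2zg-N^{-1}\operatorname{Tr}\mathcal R^2W,\\
\partial_x\mathsf G&=(E+z^2+g)\partial_z\mathsf G+\epsilon Ng-y^*\mathcal RW\mathcal Ry+\chi^*\mathcal Ry+y^*\mathcal R\chi .\end{aligned}\tag{13}$$
These Itô equations hold across the poles of $Z$, because $\mathcal R$, $\mathcal Ry$ and $\mathsf G$ are smooth functions of the solution of the linear problem. We stop when $\|\operatorname{Im}\mathsf G_x(z_*)\|$ reaches a fixed level. Until then $\mathcal Ry$ and $\partial_z\mathsf G$ are bounded for $z$ in compact sets.

Put $d(z)=|z-z_*|/\sqrt{\operatorname{Im}z\operatorname{Im}z_*}$ and fix $d_0>d(i)$. The next lemma combines the method of characteristics (see [vSW]) with hyperbolic contraction (see [HRS]). The noiseless equation for $g$ was studied in [AD].

**Lemma 4.** *There is $c>0$ such that, with probability tending to one, for all $x\le L$ up to the stopping time and all $z$ with $d(z)\le d_0$,*
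$$|g_x(z_*)-g_*|\le C(e^{-cx}+N^{-0.9}),\qquad \|\mathsf G_x(z)-\mathsf G_x(z_*)\|\le N^{-0.4}.$$

*Proof.* For each martingale term $\mathsf M$ in (13), subtract $\int_0^xe^{-(x-x')}d\mathsf M_{x'}$ from the unknown. Call the results $\hat g$ and $\hat{\mathsf G}$. They are differentiable in $x$.

The two quadratic variations grow at rates $O(N^{-2})$ and $O(N^{-1})$. By the Burkholder–Davis–Gundy inequality and Cauchy's formula, the subtracted terms and their $z$-derivatives are $O(\varepsilon)$ and $O(\sqrt\varepsilon)$ respectively, where $\varepsilon=N^{-0.9}$. This holds with probability tending to one, uniformly for $x\le L$ and $d(z)\le3d_0$. Likewise $g_0(z)=-1/(z+i)+O(\varepsilon)$, since $\mathbb E|\operatorname{Tr}S^n|^2\le n$ for Haar $S$.

From a point $(x_1,z)$ with $d(z)\le d_0$, run the characteristic $\dot z=-(E+z^2+\hat g)$ backwards. Put $w=-1/\hat g-z$, and suppose for now that $d(z),d(w)\le3d_0$ on all of $[0,x_1]$. By (13),
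$$\dot w=E+w^2+\hat g+O(\varepsilon),\qquad \hat g=-1/(z+w),\qquad w(0)=i+O(\varepsilon).$$
The point $z=w=z_*$ is an equilibrium of the unperturbed system. We have
$$\hat g-g_*=\hat gg_*(z+w-2z_*),\qquad \operatorname{Im}\hat g=|\hat g|^2(\operatorname{Im}z+\operatorname{Im}w).$$
With $\rho=\operatorname{Im}w/\operatorname{Im}z$, direct differentiation therefore gives
$$\begin{aligned}\frac{d}{dx}\log d(z)&=\tfrac12|\hat g-\bar g_*|^2+\tfrac12\big(\rho|\hat g|^2+|g_*|^2\big)-\operatorname{Re}\Big(\hat gg_*\frac{w-z_*}{z-z_*}\Big)\\
&\ge c+\sqrt\rho\,|\hat gg_*|\Big(1-\frac{d(w)}{d(z)}\Big),\qquad c=\tfrac12(\operatorname{Im}g_*)^2 .\end{aligned}$$
So $d(z)'\ge c\,d(z)$ wherever $d(z)\ge d(w)$. Symmetrically, $d(w)'\le-c\,d(w)+C\varepsilon$ wherever $d(w)\ge d(z)$. It follows that
$$\max\{d(z),d(w)\}(x)\le e^{-c(x_1-x)}d(z(x_1))+e^{-cx}d(w(0))+C\varepsilon. \tag{14}$$
Indeed, consider the point where the left side exceeds the two exponentials the most. If the excess is positive and due to $d(z)$, then $x<x_1$, and the excess would still increase to the right. If it is due to $d(w)$, then $x>0$, and the derivative from the left bounds it by $C\varepsilon$.

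The right side of (14) is less than $3d_0$, so our supposition holds for all $x_1$ by continuity from $x_1=0$. Taking $z(x_1)=z_*$ and $x=x_1$ gives the first estimate.

Along a characteristic, $\hat{\mathsf G}$ has derivative $O(\sqrt\varepsilon)$. Follow the two characteristics from $(x_1,z)$ and $(x_1,z_*)$. If $x_1\le2\log^2N$, follow them to $x=0$, where $\mathsf G=0$. Otherwise follow them for a distance $\log^2N$, after which both are within $C\varepsilon$ of $z_*$ by (14). In either case the second estimate follows. ∎

Now evaluate (13) at $z=z_*$, where $E+z^2+g=g-g_*$. Lemma 4 and Cauchy's formula give $\partial_z\mathsf G=O(N^{-0.4})$. So the first drift term integrates to $O(N^{-0.3})$, and the second to $(x/L)\,g_*/\operatorname{Im}g_*+o(1)$.

The terms containing $\chi$ have total quadratic variation $O(\epsilon L)=O(1/N)$. For the remaining martingale $\mathsf M$, the identities $Y=\operatorname{Im}z_*\;y^*\mathcal R\mathcal R^*y$ and $\partial_z\mathsf G=y^*\mathcal R^2y$ give
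$$d\langle\mathsf M_{ab},\overline{\mathsf M_{cd}}\rangle=\frac{Y_{ac}Y_{db}}{N(\operatorname{Im}z_*)^2}\,dx,\qquad 
d\langle\mathsf M_{ab},\mathsf M_{cd}\rangle=\frac{\partial_z\mathsf G_{ad}\,\partial_z\mathsf G_{cb}}N\,dx .$$
The second bracket is negligible. In the time $t=x/(4N(\operatorname{Im}z_*)^2)$, the process $\mathsf G_x(z_*)$ therefore converges to $\mathsf G_t$, up to a real scalar. The limit does not explode, so the stopping can be removed.

Finally, $\mathsf G_L(i)=\mathsf G_L(z_*)+o(1)$ by Lemma 4, and the right boundary condition is (12) with $d=0$. This proves (11) for $\mathcal H_L$. By Lemma 3, $H$ and $\mathcal H_L$ have the same limiting point process. Together with Secs. 4 and 6A, this proves Theorem 1. ∎

## 7 Discussion and open problems

Formula (2) gives the probability of any number of levels in an interval. In particular, the number variance of the limit is
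$$s-2\int_0^\ell(\ell-t)\,\mathsf K(t)\mathsf K(-t)\,dt .$$
By (3), level repulsion is exactly quadratic at every finite length, so the fractional exponents of interpolation formulas are only effective ones. For small $\ell$ the coefficient in (3) is $\frac{\pi^2}3(1+\frac2{15}\ell^2+\dots)$. This agrees with the perturbative correction of Kravtsov and Mirlin [KM] for a wire of conductance $1/\ell$.

The following are not proved here.

- *Other models.* We expect (2) to hold for $\mathcal H_L$ with Dirichlet conditions, and for the limit constructed in [GR].
- *Large spacings.* The asymptotics of $D_\ell(s)$ as $s\to\infty$ is now a problem about a truncated Wiener–Hopf determinant.
- *The classes $\beta=1,4$.* The winding argument of Sec. 2 has analogues there, but Lemma 1 uses the unitary group in an essential way.

## References

[AD] R. Allez, L. Dumaz, *J. Stat. Phys.* **160**, 681 (2015).

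[AF] A. Altland, D. Fuchs, *Phys. Rev. Lett.* **74**, 4269 (1995).

[BRe] C. W. J. Beenakker, B. Rejaei, *Phys. Rev. B* **49**, 7499 (1994).

[BRa] A. Borodin, E. M. Rains, *J. Stat. Phys.* **121**, 291 (2005).

[CIM] G. Casati, F. Izrailev, L. Molinari, *J. Phys. A* **24**, 4755 (1991).

[DKS] P. Diaconis, K. Khare, L. Saloff-Coste, *Statist. Sci.* **23**, 151 (2008).

[EL] K. B. Efetov, A. I. Larkin, *Sov. Phys. JETP* **58**, 444 (1983).

[EK] S. N. Ethier, T. G. Kurtz, *Markov Processes: Characterization and Convergence* (Wiley, 1986).

[EM] B. Eynard, M. L. Mehta, *J. Phys. A* **31**, 4449 (1998).

[FZ] J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

[F] Y. V. Fyodorov, The $N$-channel white-noise Schrödinger operator in all three Dyson classes. I, arXiv:2611.21067.

[FLD] Y. V. Fyodorov, P. Le Doussal, Exact spectral integrability of a finite-channel random Schrödinger operator, arXiv:2610.27154.

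[FM] Y. V. Fyodorov, A. D. Mirlin, *Phys. Rev. Lett.* **67**, 2405 (1991).

[GR] P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.

[HRS] J. W. Helton, R. Rashidi Far, R. Speicher, *Int. Math. Res. Not.* **2007**, rnm086.

[KS] R. Killip, M. Stoiciu, *Duke Math. J.* **146**, 361 (2009).

[KM] V. E. Kravtsov, A. D. Mirlin, *JETP Lett.* **60**, 656 (1994).

[MSB] L. Marin, H. Schulz-Baldes, *J. Spectr. Theory* **3**, 47 (2013).

[N] Yu. A. Neretin, *Duke Math. J.* **114**, 239 (2002).

[OV] G. Olshanski, A. Vershik, *Amer. Math. Soc. Transl. Ser. 2* **175**, 137 (1996).

[vSW] P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, *Electron. Commun. Probab.* **24** (2019).

[VV] B. Valkó, B. Virág, *Invent. Math.* **177**, 463 (2009).

[YY] H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
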